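\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{On cluster formation and the low-Mach number limit\\ for the inelastic Boltzmann equation}
\author{Claude}
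\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a freely cooling gas of inelastic hard spheres in the three-dimensional torus. The Knudsen number $\eps$ is small and the restitution coefficient $\alpha$ satisfies $1-\alpha^2=\lambda\eps^2$, with arbitrary $\lambda>0$.

We first prove that every smooth solution of the low-Mach number system of granular hydrodynamics is a limit of solutions of the inelastic Boltzmann equation, whatever the size of its density variations. We then prove that the gas forms clusters if $\lambda$ exceeds an explicit threshold. Perturbations of a uniform Maxwellian whose size tends to zero with $\eps$ develop a density contrast which is bounded away from $1$, and which is exponentially large in $\sqrt\lambda$.

The main tool is the modified divergence-free velocity of Danchin and Liao. At the kinetic level, it separates the slow thermal mode from the sound waves, and shows that the linearized Boltzmann flow loses at most one power of $\eps$.
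\end{abstract}

\section{Introduction}

The inelastic Boltzmann equation
\begin{equation}\label{eq:B}
\pa_tF+\frac1\eps\,v\cdot\nabla_xF=\frac1{\eps^2}\,Q_\alpha(F,F)
\end{equation}
describes a dilute gas of hard spheres which lose energy when they collide and receive none from outside.

The unknown $F(t,x,v)\geq0$ is the density of particles with position $x\in\T^3=\R^3/\Z^3$ and velocity $v\in\R^3$. The Knudsen number $\eps$ compares the mean free path with the side of the box, and time is measured on the diffusive scale. Let $\alpha\in(0,1]$ be the restitution coefficient and $\beta=(1+\alpha)/2$. Particles with velocities $v$ and $v_*$ leave a collision with velocities
$$
v'=v-\tfrac\beta2(z-|z|\omega),\qquad v'_*=v+v_*-v',\qquad\hbox{where }\ z=v-v_*,\quad\omega\in\mathbb S^2.
$$
With $d\omega$ the uniform probability measure and $\nu_f=|\cdot|*f$, the collision operator is defined by
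$$
\begin{gathered}
2Q_\alpha(f,g)=Q^+_\alpha(f,g)+Q^+_\alpha(g,f)-\nu_gf-\nu_fg,\\
\int Q^+_\alpha(f,g)\,\psi\,dv=\iiint|z|\,f(v)g(v_*)\,\psi(v')\,d\omega\,dv\,dv_*.
\end{gathered}
$$
Collisions conserve mass and momentum, but $|v'|^2+|v'_*|^2\leq|v|^2+|v_*|^2$. More precisely,
\begin{equation}\label{eq:cons}
\int Q_\alpha(f,g)\,\bigl(1,v,\tfrac12|v|^2\bigr)\,dv=\Bigl(0,\,0,\,-\frac{1-\alpha^2}{16}\iint|z|^3f(v)g(v_*)\,dv\,dv_*\Bigr).
\end{equation}

A homogeneous gas cools like $t^{-2}$, as found by Haff \cite{Haff}. In a large box, however, the gas does not stay homogeneous. It gathers into dense and cold \emph{clusters}, as Goldhirsch and Zanetti observed in simulations \cite{GZ}. Linearized hydrodynamics \cite{GZ,McN} predicts that this happens in boxes larger than a multiple of $(1-\alpha^2)^{-1/2}$ mean free paths. We therefore assume throughout that
\begin{equation}\label{eq:regime}
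1-\alpha^2=\lambda\eps^2\qquad\hbox{for some fixed }\ \lambda>0.
\end{equation}

Let us describe the formal limit $\eps\to0$. Sound waves are fast and equalize the pressure. Hence $F$ should be close to a Maxwellian
$$
M=\frac{\rho}{(2\pi T)^{3/2}}\,e^{-|v|^2/2T}\qquad\hbox{with}\quad\rho(t,x)\,T(t,x)=P(t).
$$
Write $Q=Q_1$ for the elastic operator, $\cL=-2Q(M,\cdot)$, and
$$
A=\tfrac12v(|v|^2-5T),\qquad B=(v\otimes v)^\circ,
$$
where $^\circ$ denotes the trace-free part. Call a function \emph{microscopic} if its moments against $1$, $v$ and $|v|^2$ vanish. Let $M\hat A$ and $M\hat B$ be the microscopic solutions of $\cL(M\hat A)=MA$ and $\cL(M\hat B)=MB$. The conductivity $\kappa=\kappa_0\sqrt T$ and the viscosity $\mu=\mu_0\sqrt T$, where $\kappa_0,\mu_0>0$ are numerical constants, are given by
\begin{equation}\label{eq:coef}
\int MA_i\hat A_j\,dv=\kappa T^2\delta_{ij},\qquad
\int MB_{ij}\hat B_{kl}\,dv=\mu T\bigl(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\bigr).
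\end{equation}
Since $v\cdot\nabla M=MA\cdot\nabla T/T^2$, one expects that $F=M+\eps F_1+O(\eps^2)$ with
\begin{equation}\label{eq:F1}
F_1=M\Bigl(\frac{u\cdot v}{T}-\frac{\hat A\cdot\nabla T}{T^2}\Bigr)
\end{equation}
for some vector field $u(t,x)$. Let $Su=\frac12(\nabla u+{}^t\nabla u)^\circ$. A classical computation for elastic collisions \cite{BLUY,Bob,Sone} gives, for two numerical constants $c_1$ and $c_2$,
\begin{equation}\label{eq:stress}
\begin{gathered}
\int\hat B\,\bigl(Q(F_1,F_1)-v\cdot\nabla F_1\bigr)\,dv=\rho(u\otimes u)^\circ-2\mu Su+\Sigma,\\
\Sigma=P^{-1}\bigl(c_1T\nabla^2T+c_2\nabla T\otimes\nabla T\bigr)^\circ.
\end{gathered}
\end{equation}
With $\zeta=2\lambda/\sqrt\pi$, the balance laws become the \emph{low-Mach number granular system}
\begin{equation}\label{eq:limit}
\left\{\begin{array}{l}
\pa_t\rho+\dv(\rho u)=0,\qquad\rho T=P(t),\\[.5ex]
\pa_t(\rho u)+\dv\bigl(\rho u\otimes u-2\mu Su+\Sigma\bigr)+\nabla\Pi=0,\\[.5ex]
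\frac32P'+\frac52P\dv u=\dv(\kappa\nabla T)-\zeta\rho^2T^{3/2}.
\end{array}\right.
\end{equation}
Its one-dimensional version was introduced by Meerson, Fouxon and Vilenkin \cite{MFV}. They found its inhomogeneous cooling states and observed numerically that these attract the solutions.

The validity of granular hydrodynamics and the formation of clusters are long-standing mathematical questions; see the surveys \cite{Vil,CHMR}. The stability of the cooling state among \emph{homogeneous} solutions was proved by Mischler and Mouhot \cite{MM}, for $\alpha$ close to $1$. Tristani \cite{Tri} treated weakly inhomogeneous gases in a heat bath. Jabin and Rey \cite{JR} derived pressureless gas dynamics from a strongly inelastic one-dimensional model. The work closest to ours is that of Alonso, Lods and Tristani \cite{ALT}. In the regime \eqref{eq:regime} with \emph{small} $\lambda$, they proved that fluctuations \emph{of size $\eps$} about the homogeneous cooling state are stable and obey a forced incompressible Navier-Stokes-Fourier system. The limit density is then constant. We know of no derivation of granular hydrodynamics from \eqref{eq:B} with a non-constant limit density, and of no proof that solutions of \eqref{eq:B} form clusters.

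For elastic collisions, System \eqref{eq:limit} with $\zeta=0$ is the ghost effect system, derived formally in \cite{DEL,Bob,BLUY,Sone}. Huang, Wang, Wang and Yang \cite{HWWY} justified it near one-dimensional diffusion waves. Esposito, Guo, Marra and Wu \cite{EGMW} justified it for steady flows with small temperature variations. The obstacle stressed in \cite{EGMW} is present here too: the energy estimate about $M$ contains a term of size $\eps^{-1}|\nabla T|$, so that it only bounds perturbations by $e^{C/\eps}$.

We remove this obstacle by means of the change of velocity that Danchin and Liao \cite{DL} used for the low-Mach number limit of the Navier-Stokes system. They subtract the heat flux from the velocity. The new velocity is divergence free, and the system becomes a parabolic equation coupled with a Stokes system. For \eqref{eq:limit}, the cooling has to be subtracted as well, and the divergence-free field is
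\begin{equation}\label{eq:modified}
u-\frac2{5P}\Bigl(\kappa\nabla T-\zeta\,\nabla\Delta^{-1}(\rho^2T^{3/2})\Bigr).
\end{equation}
We shall build an analogue of \eqref{eq:modified} from the moments of a solution of the linearized \emph{kinetic} equation. In that variable, the singular part of the moment equations is exactly the skew-symmetric acoustic operator, and the remaining couplings are triangular.

\medbreak
For $k\geq5$, let $X$ and $X_\pm$ be the spaces with norms $\|\la v\ra^kf\|_{L^2(\R^3)}$ and $\|\la v\ra^{k\pm1/2}f\|_{L^2(\R^3)}$, where $\la v\ra=(1+|v|^2)^{1/2}$. We write $H^s(X)$ for $H^s(\T^3;X)$, and set
$$
Y^s=C\bigl([0,t_*];H^s(X)\bigr)\cap L^2\bigl(0,t_*;H^s(X_+)\bigr).
$$
Our first result justifies \eqref{eq:limit} with no smallness condition on $\lambda$ or on the solution.

\begin{thm}\label{th:limit}
Let $\lambda>0$ and let $(\rho,T,P,u,\Pi)$ be a smooth solution of \eqref{eq:limit} on $[0,t_*]\times\T^3$ with $\rho,T>0$. There exist $k\geq5$, positive constants $\eps_0,C,C_0$, and smooth functions $F_2,\dots,F_{20}$ with Gaussian decay in $v$, such that the following holds for $0<\eps\leq\eps_0$, with $\alpha$ given by \eqref{eq:regime} and
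$$
F_a:=M+\eps F_1+\dots+\eps^{20}F_{20}.
$$
\begin{itemize}
\item If $F^{\rm in}\geq0$ and $\|F^{\rm in}-F_a(0)\|_{H^2(X)}\leq\eps^{19}$, then \eqref{eq:B} has a unique solution $F\in Y^2$ with $F(0)=F^{\rm in}$. It is nonnegative and
\begin{equation}\label{eq:conv}
\sup_{0\leq t\leq t_*}\|F-M-\eps F_1\|_{H^2(X)}\leq C\eps^2.
\end{equation}
\item Such data exist: one may take $F^{\rm in}=F_a(0)\,1_{|v|^2\leq C_0|\log\eps|}$.
\end{itemize}
In particular, $\int F\,dv$, $\eps^{-1}\int vF\,dv$ and $\frac13\int|v|^2F\,dv$ converge uniformly to $\rho$, $\rho u$ and $P$.
\end{thm}

Let us now turn to clustering. We set $M_*=(2\pi)^{-3/2}e^{-|v|^2/2}$ and
$$
\lambda_c=4\pi^{5/2}\kappa_0,\qquad
K(\lambda)=\max\Bigl\{\Bigl(\frac{2\lambda}{\lambda+\lambda_c}\Bigr)^2,\ \exp\bigl(\pi\sqrt{\lambda/\lambda_c}-4\bigr)\Bigr\}.
$$
Note that $K(\lambda)>1$ for all $\lambda>\lambda_c$.

\begin{thm}\label{th:cluster}
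Let $\lambda>\lambda_c$ and $\delta>0$. There exists $t_\delta>0$ with the following property. For every $t_*>t_\delta$ and every small enough $\eps$, Equation \eqref{eq:B} with \eqref{eq:regime} has a nonnegative solution $F$ on $[0,t_*]$ such that
$$
|F(0,x,v)-M_*(v)|\leq\delta\,e^{-|v|^2/4}\qquad\hbox{for all }(x,v),
$$
and whose density $n=\int F\,dv$ satisfies
$$
\max_xn(t,x)\geq K(\lambda)\min_xn(t,x)>0\qquad\hbox{for all }\ t\in[t_\delta,t_*].
$$
\end{thm}

\begin{rem}{\rm
The contrast $K(\lambda)$ does not depend on $\delta$. By a diagonal argument, the initial perturbation may thus be taken to vanish as $\eps\to0$. The threshold $\lambda_c$ is the value at which the longest density mode of \eqref{eq:limit} becomes linearly unstable.}
\end{rem}

Some comments on the scope of these results are in order.
\begin{itemize}
\item In Theorem \ref{th:cluster}, $\eps$ must be small in terms of $\delta$ and $t_*$. We do not prove Lyapunov instability of the homogeneous cooling state for a \emph{fixed} pair $(\alpha,\eps)$.
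\item The data in Theorem \ref{th:limit} are well prepared: they generate neither sound waves nor an initial layer. The exponent $19$ is not optimal.
\item The clusters that we construct are planar. We do not follow the shear instability up to Mach numbers of order one, which is the mechanism proposed in \cite{GZ} for generic data.
\end{itemize}

Section \ref{s:tools} collects the estimates for the collision operator. Theorem \ref{th:limit} is proved in Section \ref{s:limit}, and Theorem \ref{th:cluster} in Section \ref{s:cluster}. The proofs of two weighted estimates are given in the Appendix.

\section{Tools}\label{s:tools}

In this section and the next one, $M$ is the Maxwellian of Theorem \ref{th:limit} and $\alpha\in[1/2,1]$. We use the following conventions.
\begin{itemize}
\item The positive constants $C$ and $c$ may depend on $\lambda$, $t_*$, $k$ and the solution of \eqref{eq:limit}, but not on $\eps$ or $\alpha$.
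\item The mean value of $p$ over $\T^3$ is $\bar p$, and $\Delta^{-1}p$ stands for $\Delta^{-1}(p-\bar p)$.
\item At a given time, $\la f,g\ra=\iint fg\,M^{-1}dv\,dx$. The associated norm is $\|f\|$, and $\|f\|_\nu=\|\la v\ra^{1/2}f\|$.
\end{itemize}

\subsection{The collision operator on smooth functions}

Given $f$, we define its moments
$$
\varrho=\int f\,dv,\qquad m=\int vf\,dv,\qquad p=\frac13\int|v|^2f\,dv,\qquad\tau=\frac{p-T\varrho}\rho,
$$
and its hydrodynamic part
\begin{equation}\label{eq:P}
\bP f=M\Bigl(\frac pP+\frac{m\cdot v}P+\frac\tau T\Bigl(\frac{|v|^2}{2T}-\frac52\Bigr)\Bigr).
\end{equation}
The function $\bP^\perp f=f-\bP f$ is microscopic. It is classical \cite[Ch.~7]{CIP} that $\cL$ is self-adjoint in $L^2(M^{-1}dv)$, commutes with the orthogonal group, and satisfies
\begin{equation}\label{eq:gap}
\cL\bP=0,\qquad\la\cL f,f\ra\geq c\|\bP^\perp f\|_\nu^2.
\end{equation}
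In particular $\hat A$ is odd, $\hat B$ is even, and $\int\hat Bf\,dv=0$ whenever $f$ is radial.

Let $\cG$ be the space of smooth functions of $(t,x,v)$ all of whose derivatives are $O(M^\theta)$ for every $\theta<1$. Let $\cT=M^{-1}\cG$. It consists of the functions all of whose derivatives are $O(e^{\eta|v|^2})$ for every $\eta>0$.

\begin{prop}\label{p:smooth}
Let $F,G\in\cG$ and $\psi\in\cT$.
\begin{enumerate}[(i)]
\item The map $\alpha\mapsto Q_\alpha(F,G)$ is smooth from $[1/2,1]$ to $\cG$.
\item There is a smooth map $\alpha\mapsto\psi_\alpha\in\cT$ such that $\int2Q_\alpha(F,f)\psi\,dv=\int f\psi_\alpha\,dv$ for all $f$.
\item If $G$ is microscopic, then the microscopic solution of $\cL f=G$ belongs to $\cG$. In particular, $\hat A$ and $\hat B$ belong to $\cT$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), we use the strong form of the gain term:
$$
Q^+_\alpha(F,G)(v)=\frac1{2\pi\alpha^2}\int_{\R^3}\!\int_{\mathbb S^2}|z\cdot n|\,F\Bigl(v-\frac\beta\alpha(z\cdot n)n\Bigr)G\Bigl(v-z+\frac\beta\alpha(z\cdot n)n\Bigr)dn\,dz.
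$$
The squared lengths of the two arguments add up to at least $|v|^2+|v-z|^2$. Derivatives in $(t,x,v,\alpha)$ fall on $F$ and $G$ and produce only polynomial factors. The loss terms are handled in the same way.

For (ii), we take
$$
\psi_\alpha(v)=\iint|z|\,F(v-z)\bigl(\psi(v')+\psi(v'_*)-\psi(v)-\psi(v-z)\bigr)\,d\omega\,dz.
$$
We differentiate at fixed $z$ and use that $|v'|^2+|v'_*|^2\leq|v|^2+|v-z|^2$.

For (iii), a dilation in $v$ reduces matters to $\rho=T=1$, so that only the behavior in $v$ is at stake. The function $\tilde f=f/\sqrt M$ is in $L^2$ by \eqref{eq:gap}. It solves $\nu_M\tilde f=\tilde K\tilde f+G/\sqrt M$, where $\tilde K$ has the kernel \cite[Ch.~7]{CIP}
$$
\tilde{\mathsf k}(y,v)=\frac{c'}{|y-v|}\exp\Bigl(-\frac{|y-v|^2}8-\frac{(|y|^2-|v|^2)^2}{8|y-v|^2}\Bigr)-c''|y-v|\,e^{-(|y|^2+|v|^2)/4}.
$$
For $a<1/4$, we have $|\tilde{\mathsf k}|\,e^{a||y|^2-|v|^2|}\leq C|y-v|^{-1}e^{-c|y-v|^2}$. Hence $\tilde K$ is bounded on $L^2$ with the weight $\min(e^{a|v|^2},R)$, uniformly in $R$. As $\nu_M\geq c\la v\ra$, we get $e^{a|v|^2}\tilde f\in L^2$. The kernels $\nabla_y(\nabla_y+\nabla_v)^j\tilde{\mathsf k}$ obey the same bound with $|y-v|^{-2}$ and a polynomial factor. So $\tilde K$ gains one derivative, at the price of an arbitrarily small decrease of $a$. Iteration and Sobolev embedding give (iii).
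\end{proof}

\subsection{Weighted estimates}

The next two statements are proved in the Appendix. For estimates of the same kind, see \cite{ACG,ALT,GMM}.

\begin{prop}\label{p:gauss}
For $F$ in a bounded subset of $\cG$, we have $|\la Q_\alpha(F,f),g\ra|\leq C\|f\|_\nu\|g\|_\nu$. Moreover,
$$
|\la Q_\alpha(M,f)-Q(M,f),g\ra|\leq o(1)\,\|f\|_\nu\|g\|_\nu\qquad\hbox{as }\alpha\to1,
$$
uniformly in $t$, $f$ and $g$.
\end{prop}

\begin{prop}\label{p:poly}
For $k\geq5$, we have
\begin{equation}\label{eq:bil}
\|Q^+_\alpha(f,g)\|_{X_-}+\|\nu_gf\|_{X_-}\leq C\bigl(\|f\|_X\|g\|_{X_+}+\|f\|_{X_+}\|g\|_X\bigr).
\end{equation}
If $k$ is large enough then, for all $(t,x)$,
\begin{equation}\label{eq:garding}
\bigl(Q^+_\alpha(M,h)+Q^+_\alpha(h,M)-\nu_Mh,\,h\bigr)_X\leq-c\|h\|_{X_+}^2+C\|h\|_X^2.
\end{equation}
\end{prop}

We fix such a $k$. Since $h\mapsto\nu_hM$ is bounded on $X$, Inequality \eqref{eq:garding} also holds for $(2Q_\alpha(M,h),h)_X$.

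These bounds make all the linear kinetic equations below well posed for fixed $\eps$. Indeed, after multiplication by $\la v\ra^k$ or by $M^{-1/2}$, each of them is free transport plus an operator which is bounded and satisfies a G{\aa}rding inequality on $L^2(\la v\ra^jdv\,dx)$, with $j=1$ or $j=3$. Lions's theorem and mollification in $x$ give a unique solution, which is continuous in time and satisfies the energy identity. Its $x$-derivatives solve the differentiated equation. To see this, take difference quotients in $L^2(X)$, where the weight does not depend on $x$, and use uniqueness in that space.

\section{The proof of Theorem \ref{th:limit}}\label{s:limit}

We first show that the linearized flow about $F_a$ grows at most like a power of $1/\eps$. We then construct $F_a$ with an error smaller than this power, and conclude by a fixed point argument.

\subsection{The linearized equations}

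We begin with the system that the modified velocity will satisfy. The operator $\cE$ in the proof is borrowed from the div-curl estimates of M\'etivier and Schochet \cite{MS}.

\begin{prop}\label{p:acoustic}
Let $a_1,a_2$ be smooth positive functions. Let $W=(w,\tilde p)$ be continuous in time with values in $L^2(\T^3)$, and solve
\begin{equation}\label{eq:acoustic}
\left\{\begin{array}{l}
\pa_tw+\eps^{-1}T\nabla\tilde p-a_1\bigl(\Delta w+\frac13\nabla\dv w\bigr)=r_1,\\[.5ex]
\pa_t\tilde p+\frac53\eps^{-1}\dv w-a_2\Delta\tilde p=r_2,
\end{array}\right.
\end{equation}
with $r=(r_1,r_2)\in L^2_t(H^{-2})$. There is a quantity $N(t)$, equivalent to $\|W(t)\|_{H^{-1}}^2$ uniformly in $\eps$, such that
$$
N'+c\|W\|_{L^2}^2\leq C\bigl(N+\|r\|_{H^{-2}}^2\bigr).
$$
\end{prop}

\begin{proof}
Write the system as $\pa_tW+\eps^{-1}\cS W+\cV W=r$. The operator $\cS W=(T\nabla\tilde p,\frac53\dv w)$ is skew-symmetric for the inner product associated with $(W,W)_t=\int(T^{-1}|w|^2+\frac35\tilde p^2)\,dx$. Set
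$$
\cE W=\bigl(w-T\nabla\dv w+\curl\curl(w/T),\ \tilde p-\dv(T\nabla\tilde p)\bigr).
$$
This operator is symmetric and elliptic, and
$$
(\cE W,W)_t=(W,W)_t+\int\bigl(|\dv w|^2+|\curl(w/T)|^2+\tfrac35T|\nabla\tilde p|^2\bigr)dx
$$
is equivalent to $\|W\|_{H^1}^2$. Since $\curl\nabla=0$ and $\dv\curl=0$, we have $\cE\cS=\cS\cE$.

Let $V=(V_1,V_2)=\cE^{-1}W$ and $N=(W,V)_t$. Then $N$ is equivalent to $\|V\|_{H^1}^2$ and to $\|W\|_{H^{-1}}^2$, and $N'\leq2(\pa_tW,V)_t+CN$. The singular term disappears, because $(\cS W,V)_t=(\cS\cE V,V)_t=0$.

Next, up to an error $O(\|V\|_{H^1}\|V\|_{H^2})$, the quantity $(\cV W,V)_t$ equals
$$
\int\frac{a_1}T\Bigl(T\nabla\dv V_1-\frac1T\curl\curl V_1\Bigr)\cdot\Bigl(\frac43\nabla\dv V_1-\curl\curl V_1\Bigr)dx+\frac35\int a_2T|\Delta V_2|^2dx.
$$
The products of $\nabla\dv V_1$ with $\curl\curl V_1$ are errors of the same kind, by integration by parts. Hence $(\cV W,V)_t\geq c\|V\|_{H^2}^2-CN$. We conclude with $|(r,V)_t|\leq C\|r\|_{H^{-2}}\|V\|_{H^2}$ and $\|W\|_{L^2}\leq C\|V\|_{H^2}$.
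\end{proof}

In the rest of this subsection, $F_a=M+\eps F_1+\eps^2F_\eps$, where $F_1\in\cG$ is \emph{odd} in $v$ and $F_\eps$ is bounded in $\cG$. We set
$$
\cC f=2Q_\alpha(F_a,f),\qquad d_\eps(v)=|v|^3\,1_{|v|\geq\eps^{-1/4}},\qquad\|f\|_\eps^2=\|f\|^2+\|\eps\nabla_xf\|^2,
$$
and consider the equation
\begin{equation}\label{eq:damped}
\eps^2\pa_tf+\eps\,v\cdot\nabla f=\cC f-d_\eps f.
\end{equation}
The artificial damping $d_\eps$ controls large velocities, and will be removed in Proposition \ref{p:linear}. The following estimate is the core of the paper. Weighting the thermal mode by $\eps$ relative to the acoustic ones is an idea from Alazard's work on the Navier-Stokes system \cite{Ala}.

\begin{prop}\label{p:main}
For small $\eps$, the solutions of \eqref{eq:damped} satisfy
$$
\|f(t)\|_\eps\leq C\eps^{-1}\|f(s)\|_\eps\qquad\hbox{for }\ 0\leq s\leq t\leq t_*.
$$
\end{prop}

\begin{proof}
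Let $g=\bP^\perp f$, and
$$
E=\eps^2\|f\|_\eps^2,\qquad D_1=\|g\|_\eps^2,\qquad D_2=\|\eps\nabla(\varrho,m,p)\|_{L^2}^2,\qquad D=D_1+D_2.
$$
We write $O_0(f)$ for any moment $\int f\psi_\eps\,dv$ such that all the $(t,x)$-derivatives of $\psi_\eps$ are $O(e^{\eta|v|^2})$ for every $\eta>0$, uniformly in $\eps$. For a function of $(t,x)$ such as $m$, we write $O_0(m)$ for its product with a coefficient that is smooth uniformly in $\eps$. Finally, $O_j(\cdot)$ is a sum of $x$-derivatives of order at most $j$ of terms $O_0(\cdot)$. By \eqref{eq:P},
$$
O_0(f)=O_0(\varrho,p)+O_0(m)+O_0(g).
$$

\subsubsection*{Step 1. The moment equations}
For $\psi\in\cT$, we have $\int d_\eps f\psi\,dv=\eps^jO_0(f)$ for every $j$. Since $1-\alpha=O(\eps^2)$, Proposition \ref{p:smooth}(ii) gives
\begin{equation}\label{eq:test}
\int(\cC f-d_\eps f)\psi\,dv=-\int\cL f\,\psi\,dv+2\eps\int Q(F_1,f)\psi\,dv+\eps^2O_0(f).
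\end{equation}
Let $q,\Xi,\hat q,\hat\Xi$ be the moments of $f$ against $A,B,\hat A,\hat B$. All four are $O_0(g)$. From \eqref{eq:cons}, we get
\begin{equation}\label{eq:moments}
\left\{\begin{array}{l}
\eps\pa_t\varrho+\dv m=\eps^2O_0(f),\\[.5ex]
\eps\pa_tm+\nabla p+\dv\Xi=\eps^2O_0(f),\\[.5ex]
\frac35\eps\pa_tp+\dv\bigl(Tm+\frac25q\bigr)=\eps O_0(f).
\end{array}\right.
\end{equation}
Now test \eqref{eq:damped} against $\hat A$ and $\hat B$. We have $\int\cL f\,\hat A\,dv=q$ and $\int\cL f\,\hat B\,dv=\Xi$. Computing the fluxes of $\bP f$ from \eqref{eq:coef} and \eqref{eq:P}, we find
\begin{align}
q&=-\eps^2\pa_t\hat q-\eps\kappa\nabla\tau+\eps O_1(g)+\eps O_0(f),\label{eq:q}\\
\Xi&=-\eps^2\pa_t\hat\Xi-\frac{2\eps\mu}\rho Sm+\eps O_0(m)+\eps O_1(g)+\eps^2O_0(f).\label{eq:Xi}
\end{align}
It is essential that \eqref{eq:Xi} contains no term $\eps O_0(\varrho,p)$. The reason is parity: the integrals $\int f\,v\hat B\,dv$, $\int f\,v\cdot\nabla_x\hat B\,dv$ and $\int Q(F_1,f)\hat B\,dv$ vanish when $f$ is even in $v$.

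\subsubsection*{Step 2. The kinetic energy estimate}
Set
$$
\chi=\eps\,\frac{A\cdot\nabla T}{2T^2}+\eps^2\,\frac{\pa_tM}{2M},
$$
so that $|\chi|\leq C\eps\la v\ra^3$. The energy identity is
$$
\frac{\eps^2}2\frac d{dt}\|f\|^2+\la d_\eps f,f\ra=\la\cC f,f\ra-\la\chi f,f\ra.
$$
By \eqref{eq:cons}, we have $|\la\cC f,\bP f\ra|\leq C\eps^2\|f\|^2$. By $\cL\bP=0$ and Proposition \ref{p:smooth}(i), we have $|\la\cC\bP f,g\ra|\leq C\eps\|f\|\|g\|$. By \eqref{eq:gap} and Proposition \ref{p:gauss}, we have $\la\cC g,g\ra\leq-c\|g\|_\nu^2$ for small $\eps$.

Since $A$ is odd, it couples only the even part of $\bP f$ with the odd one. Thus
$$
|\la\chi\bP f,\bP f\ra|+|\la\chi\bP f,g\ra|\leq C\eps\|f\|\bigl(\|m\|_{L^2}+\|g\|+\eps\|f\|\bigr).
$$
Splitting at $|v|=\eps^{-1/4}$, we also have
$$
|\la\chi g,g\ra|\leq C\eps^{1/2}\|g\|_\nu^2+C\eps\la d_\eps f,f\ra+C\eps^2\|f\|^2.
$$
Altogether,
\begin{equation}\label{eq:basic}
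\eps^2\frac d{dt}\|f\|^2+c\|g\|_\nu^2\leq C\eps^2\|f\|^2+C\eps\|f\|\,\|m\|_{L^2}.
\end{equation}

The function $f_j=\eps\pa_jf$ has momentum $\eps\pa_jm$. It solves \eqref{eq:damped} with the additional right-hand side $2\eps Q_\alpha(\pa_jF_a,f)$. By Proposition \ref{p:gauss} and \eqref{eq:cons},
$$
\eps\,|\la Q_\alpha(\pa_jF_a,f),f_j\ra|\leq C\eps\bigl(\|f\|+\|g\|_\nu\bigr)\|\bP^\perp f_j\|_\nu+C\eps^3\|f\|\|f_j\|.
$$
Moreover $\|\eps\pa_jg\|\leq\|\bP^\perp f_j\|+C\eps\|f\|$. Adding \eqref{eq:basic} and its analogues for the $f_j$, we obtain
\begin{equation}\label{eq:E}
E'+cD_1\leq CE+C\sqrt E\,\bigl(\|m\|_{L^2}+\sqrt{D_2}\bigr).
\end{equation}
The energy $E$ controls only $\eps m$, so it remains to estimate $D_2$ and $\|m\|_{L^2}$.

\subsubsection*{Step 3. Dissipation of the moments}
We use cross terms in the manner of Kawashima \cite{Kaw}. Write $\simeq$ for equality up to terms bounded in $L^2$ by $C\sqrt{E+D_1}$. From \eqref{eq:moments}, \eqref{eq:q} and \eqref{eq:Xi},
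$$
\eps^2\pa_tm\simeq-\eps\nabla p,\qquad
\eps^2\pa_t\Bigl(\frac\rho{2\mu}\hat\Xi\Bigr)\simeq-\eps Sm,\qquad
\eps^2\pa_t\Bigl(\frac{\hat q}\kappa\Bigr)\simeq-\eps\nabla\tau,
$$
and $\eps^2\pa_t(p,\tau)\simeq O_0(\eps\nabla m)$. For $\eta>0$, let
$$
I=\eps^3\int\Bigl(\eta\,m\cdot\nabla p+\frac\rho{2\mu}\hat\Xi:\nabla m+\frac{\hat q}\kappa\cdot\nabla\tau\Bigr)dx,\qquad\hbox{so that }\ |I|\leq CE.
$$
We differentiate $I$, integrating by parts when $\pa_t$ falls on a gradient. As $\|Sm\|_{L^2}^2\geq\frac12\|\nabla m\|_{L^2}^2$, we get
$$
I'\leq-\eta\|\eps\nabla p\|_{L^2}^2-\bigl(\tfrac12-C\eta\bigr)\|\eps\nabla m\|_{L^2}^2-\|\eps\nabla\tau\|_{L^2}^2+C\sqrt{E+D_1}\sqrt{E+D}.
$$
Fixing $\eta$ small, we conclude that
\begin{equation}\label{eq:I}
I'+cD_2\leq C(E+D_1).
\end{equation}

\subsubsection*{Step 4. The modified velocity}
Let $\sigma=\frac35p-T\varrho$, which is proportional to the entropy perturbation. Then $\rho\tau=\sigma+\frac25p$. The term $\dv m$ cancels in the equation for $\sigma$, so that \eqref{eq:moments} gives
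\begin{equation}\label{eq:slow}
\eps\pa_t\sigma=O_0(m)+O_1(g)+\eps O_0(f),\qquad\eps\pa_t(\varrho,p)=O_1(m)+O_1(g)+\eps O_0(f).
\end{equation}
Insert \eqref{eq:q} and \eqref{eq:Xi} in \eqref{eq:moments}. For some vector $b=O_0(\varrho,p)$ and some scalar $\ell=O_0(\varrho,p)$, we obtain
\begin{gather}
\pa_t\bigl(m-\eps\dv\hat\Xi\bigr)+\frac1\eps\nabla p-\dv\Bigl(\frac{2\mu}\rho Sm\Bigr)=O_1(m)+O_2(g)+\eps O_1(f),\label{eq:m}\\
\begin{split}
\frac35\pa_t\Bigl(p-\frac{2\eps}3\dv\hat q\Bigr)+\frac1\eps\dv\Bigl(Tm-\frac{2\eps\kappa}{5\rho}\nabla\sigma+\eps b\Bigr)-\dv\Bigl(\frac{4\kappa}{25\rho}\nabla p\Bigr)\qquad\\=\ell+O_1(m)+O_2(g).
\end{split}\label{eq:p}
\end{gather}
The term $\ell$ comes from the cooling. It is singular, since $E$ controls only $\eps\ell$, and the same is true of the terms containing $\sigma$ and $b$. Following \eqref{eq:modified}, we absorb all three in the velocity:
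\begin{equation}\label{eq:w}
w=T\bigl(m-\eps\dv\hat\Xi\bigr)-\eps\Bigl(\frac{2\kappa}{5\rho}\nabla\sigma-b+\nabla\Delta^{-1}\ell\Bigr),\qquad
\tilde p=p-\bar p-\frac{2\eps}3\dv\hat q.
\end{equation}
Observe that
\begin{equation}\label{eq:close}
\|w-Tm\|_{L^2}+\|\tilde p-(p-\bar p)\|_{L^2}\leq C\sqrt{E+D}.
\end{equation}

We claim that $W=(w,\tilde p)$ solves \eqref{eq:acoustic} with $a_1=\mu/\rho$, $a_2=4\kappa/(15\rho)$ and
\begin{equation}\label{eq:r}
\|r\|_{H^{-2}}\leq C\bigl(\|W\|_{H^{-1}}+\sqrt{E+D}\bigr).
\end{equation}
To see this, multiply \eqref{eq:m} by $T$ and take the mean-free part of \eqref{eq:p}. The remainders are of four kinds.
\begin{itemize}
\item Replacing the singular terms by $\eps^{-1}T\nabla\tilde p$ and $\eps^{-1}\dv w$ costs $O_2(g)$.
\item By \eqref{eq:slow}, the time derivative of the last bracket in $w$, with its factor $\eps$, consists of terms $O_1(m)+O_2(g)+\eps O_1(f)$, possibly composed with $\nabla\Delta^{-1}$.
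\item Replacing $Tm$ by $w$ and $p-\bar p$ by $\tilde p$ in the second order terms costs $C\sqrt{E+D}$ in $H^{-2}$, by \eqref{eq:close}.
\item Derivatives of the coefficients produce $O_1(m)+O_1(\tilde p)+O_1(g)$.
\end{itemize}
Now $\|O_2(g)+\eps O_1(f)\|_{H^{-2}}\leq C\sqrt{E+D_1}$, and $\|O_1(m)\|_{H^{-2}}\leq C\|m\|_{H^{-1}}$. Together with \eqref{eq:close}, this proves \eqref{eq:r}. Proposition \ref{p:acoustic} then gives
\begin{equation}\label{eq:N}
N'+c\|W\|_{L^2}^2\leq C(N+E+D).
\end{equation}

\subsubsection*{Step 5. Conclusion}
Let $H=E+\eta_1I+\eta_2N$ with $0<\eta_2\ll\eta_1\ll1$. Then $H$ is equivalent to $E+N$. By \eqref{eq:close}, we have $\|m\|_{L^2}\leq C(\|W\|_{L^2}+\sqrt{E+D})$. Hence \eqref{eq:E}, \eqref{eq:I} and \eqref{eq:N} imply that
$$
H'+c\bigl(D+\|W\|_{L^2}^2\bigr)\leq CH+C\sqrt E\,\bigl(\|W\|_{L^2}+\sqrt D\bigr).
$$
Young's inequality gives $H'\leq CH$. Since $c\,\eps^2\|f\|_\eps^2\leq H\leq C\|f\|_\eps^2$, the proposition follows.
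\end{proof}

We now remove the damping and pass to polynomial weights. The splitting is in the spirit of Caflisch \cite{Caf} and of Gualdani, Mischler and Mouhot \cite{GMM}.

\begin{prop}\label{p:linear}
For small $\eps$, the solution of
\begin{equation}\label{eq:lin}
\pa_tR+\eps^{-1}v\cdot\nabla R=\eps^{-2}\cC R+J,\qquad R(0)=R_0,
\end{equation}
satisfies $\|R\|_{Y^2}\leq C\eps^{-8}\bigl(\|R_0\|_{H^2(X)}+\|J\|_{L^2_tH^2(X_-)}\bigr)$.
\end{prop}

\begin{proof}
By Proposition \ref{p:poly}, we have $(\cC h,h)_X\leq-c\|h\|_{X_+}^2+C\|h\|_X^2$ for small $\eps$. So, if $L$ is a large constant, the multiplier $\cA=L\,1_{|v|\leq L}$ satisfies
$$
((\cC-\cA)h,h)_X\leq-\tfrac c2\|h\|_{X_+}^2.
$$
We look for $R=h+f$, with $h(0)=R_0$, $f(0)=0$ and
\begin{align*}
\pa_th+\eps^{-1}v\cdot\nabla h&=\eps^{-2}(\cC-\cA)h+J+\eps^{-2}d_\eps f,\\
\pa_tf+\eps^{-1}v\cdot\nabla f&=\eps^{-2}(\cC-d_\eps)f+\eps^{-2}\cA h.
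\end{align*}
Let $[f]=\sup_t(\|f\|+\|\nabla_xf\|)$ and $\mathsf d=\|R_0\|_{H^1(X)}+\|J\|_{L^2_tH^1(X_-)}$. Because of the Gaussian weight, $\|d_\eps f\|_{H^1(X)}\leq C\eps^{10}[f]$. The energy estimates for $h$ and then for $\nabla_xh$ give
$$
\|h\|_{L^\infty_tH^1(X)}+\eps^{-1}\|h\|_{L^2_tH^1(X_+)}\leq C\bigl(\mathsf d+\eps^9[f]\bigr).
$$
As $\cA h$ has compact support in $v$, Duhamel's formula and Proposition \ref{p:main} give
$$
[f]\leq C\eps^{-4}\|h\|_{L^2_tH^1(X)}.
$$
For small $\eps$, the coupled system is thus solved by a Neumann series, and $\|h+f\|_{Y^1}\leq C\eps^{-3}\mathsf d$. By uniqueness, $h+f=R$.

Finally, $\pa_jR$ solves \eqref{eq:lin} with the source $\pa_jJ+2\eps^{-2}Q_\alpha(\pa_jF_a,R)$. Applying the $Y^1$ estimate to it, and using \eqref{eq:bil}, we get the result.
\end{proof}

\subsection{The hydrodynamic limit}

\subsubsection*{Step 1. The approximate solution}
By \eqref{eq:regime} and Proposition \ref{p:smooth}(i), the operator $Q_\alpha$ has a Taylor expansion $\sum_j\eps^{2j}Q^{(j)}$ on $\cG$, with $Q^{(0)}=Q$. Each $Q^{(j)}$ commutes with the orthogonal group. Starting from $F_0=M$, we look for $F_n\in\cG$ with the parity of $n$ in $v$, such that
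\begin{equation}\label{eq:hilbert}
\pa_tF_{n-2}+v\cdot\nabla F_{n-1}=\sum_{2j+a+b=n}Q^{(j)}(F_a,F_b).
\end{equation}
The terms containing $F_n$ add up to $-\cL F_n$. So, by Proposition \ref{p:smooth}(iii), the microscopic part of \eqref{eq:hilbert} determines $\bP^\perp F_n\in\cG$, with the right parity, from $F_0,\dots,F_{n-1}$.

There remain the moments of \eqref{eq:hilbert}. Let $(\varrho_n,m_n,p_n)$ be the moments of $F_n$. The equation of order $1$ holds with \eqref{eq:F1}, since $\nabla P=0$. By parity, the other moment equations read, for even $n\geq0$,
\begin{equation}\label{eq:solv}
\left\{\begin{array}{l}
\pa_t\varrho_n+\dv m_{n+1}=0,\\[.5ex]
\frac32\pa_tp_n+\dv\bigl(\frac52Tm_{n+1}+\int AF_{n+1}\,dv\bigr)=-\frac\lambda{16}\sum_{a+b=n}\iint|z|^3F_a(v)F_b(v_*)\,dv\,dv_*,\\[.5ex]
\pa_tm_{n+1}+\nabla p_{n+2}+\dv\int BF_{n+2}\,dv=0.
\end{array}\right.
\end{equation}
For $n=0$, this is \eqref{eq:limit} with $\nabla p_2=\nabla(\Pi+\frac13\rho|u|^2)$. Here we use \eqref{eq:stress}, the identity $\iint|z|^3M(v)M(v_*)\,dv\,dv_*=32\rho^2T^{3/2}/\sqrt\pi$, and the fact that $\pa_tM$ and $Q^{(1)}(M,M)$ are radial.

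Let $n\geq2$ be even, and assume that $F_0,\dots,F_{n-1}$, $\bP^\perp F_n$ and $p_n-\bar p_n$ are known. The unknowns in \eqref{eq:solv} are $Z=(\varrho_n,\bar p_n)$, $m=m_{n+1}$ and $\nabla p_{n+2}$. We compute the two fluxes by testing \eqref{eq:hilbert} against $\hat A$ and $\hat B$, as for \eqref{eq:q} and \eqref{eq:Xi}. The term $\pa_t\bP F_n$ is radial and does not contribute. The same holds for $Q(\bP F_2,\bP F_2)$, the only term that is quadratic in the unknowns when $n=2$. Writing dots for known smooth functions, we get the linear system
$$
\left\{\begin{array}{l}
\pa_t\varrho_n+\dv m=0,\\[.5ex]
\frac35\bar p_n'+\dv\bigl(Tm+\frac{2\kappa T}{5\rho}\nabla\varrho_n\bigr)=\ell_n,\qquad\ell_n=O_1(Z)+\cdots,\\[.5ex]
\pa_tm-\dv\bigl(\frac{2\mu}\rho Sm\bigr)+\nabla p_{n+2}=O_1(m)+O_3(Z)+\cdots.
\end{array}\right.
$$
We pass once more to the modified velocity
$$
w=Tm+\frac{2\kappa T}{5\rho}\nabla\varrho_n-\nabla\Delta^{-1}\ell_n.
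$$
Let $\cO_j$ denote operators of order $j$ in the scale of Sobolev spaces. The system is equivalent to
$$
\left\{\begin{array}{l}
\pa_t\varrho_n-\dv\bigl(\frac{2\kappa}{5\rho}\nabla\varrho_n\bigr)=-w\cdot\nabla T^{-1}+\cO_1(Z)+\cdots,\qquad\frac35\bar p_n'=\bar\ell_n,\\[.5ex]
T^{-1}\pa_tw-\dv\bigl(\frac{2\mu}PSw\bigr)+\nabla p_{n+2}=\cO_1(w)+\cO_3(Z)+\cO_1(\pa_tZ)+\cdots,\\[.5ex]
\dv w=0.
\end{array}\right.
$$
We solve it with zero initial data, by the standard theory of the heat and Stokes equations with smooth coefficients (see \cite[Section 4.1]{DL} for rough ones). Fix $j\geq1$. Given $w\in L^2_tH^j$, the first line has a solution with $Z\in L^2_tH^{j+2}$ and $\pa_tZ\in L^2_tH^j$. The corresponding source in the Stokes system belongs to $L^2_tH^{j-1}$, so it produces a new $w\in C_tH^j\cap L^2_tH^{j+1}$. This affine map is a contraction of $L^2_tH^j$ on time intervals of a fixed small length. Hence there is a unique solution on $[0,t_*]$. It is smooth, since $j$ is arbitrary.

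This determines $F_n$, $F_{n+1}$, $\bP^\perp F_{n+2}$ and $p_{n+2}-\bar p_{n+2}$, and closes the induction. As \eqref{eq:hilbert} holds for $n\leq20$, the error
$$
J_a=\eps^{-2}Q_\alpha(F_a,F_a)-\pa_tF_a-\eps^{-1}v\cdot\nabla F_a
$$
is $O(\eps^{19})$ in $\cG$.

\subsubsection*{Step 2. Existence}
The function $F=F_a+R$ solves \eqref{eq:B} if and only if $R$ solves \eqref{eq:lin} with
$$
J=J_a+\eps^{-2}Q_\alpha(R,R),\qquad R_0=F^{\rm in}-F_a(0).
$$
By \eqref{eq:bil} and the embedding of $H^2(\T^3)$ in $L^\infty\cap W^{1,4}$,
$$
\|Q_\alpha(R,R')\|_{L^2_tH^2(X_-)}\leq C\|R\|_{Y^2}\|R'\|_{Y^2}.
$$
By Proposition \ref{p:linear}, the associated map sends the ball of radius $r$ of $Y^2$ into the ball of radius $C(\eps^{11}+\eps^{-10}r^2)$, with Lipschitz constant $C\eps^{-10}r$. For $r=2C\eps^{11}$ and small $\eps$, it has a fixed point. This gives a solution satisfying \eqref{eq:conv}.

\subsubsection*{Step 3. Positivity and uniqueness}
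Let $F^\pm=\max(\pm F,0)$. We have
$$
-Q_\alpha(F,F)F^-\leq\bigl(Q^+_\alpha(F^+,F^-)+Q^+_\alpha(F^-,F^+)-\nu_FF^-\bigr)F^-.
$$
Moreover $F^+\leq M+|F-M|$ and $\|F-M\|_{L^\infty_x(X)}\leq C\eps$. So Proposition \ref{p:poly} gives
$$
\eps^2\frac d{dt}\|F^-\|_{L^2(X)}^2\leq C\bigl(1+\|F-M\|_{H^2(X_+)}^2\bigr)\|F^-\|_{L^2(X)}^2.
$$
Since $F^-(0)=0$, Gronwall's lemma shows that $F\geq0$.

The same kind of inequality holds for the difference of two solutions in $Y^2$, as long as both are close to $M$ in $H^2(X)$. Uniqueness follows by continuity in time.

\subsubsection*{Step 4. Admissible data}
As $F_a$ is bounded in $\cG$, we may fix $C_0$ so large that truncating $F_a(0)$ to $|v|^2\leq C_0|\log\eps|$ changes it by at most $\eps^{19}$ in $H^2(X)$. For every $\theta<1$, we have $|F_a-M|\leq C_\theta\eps M^\theta$. If $\theta$ is close enough to $1$, then $\eps M^{\theta-1}\to0$ uniformly on $|v|^2\leq C_0|\log\eps|$. Hence the truncated function is nonnegative for small $\eps$. Theorem \ref{th:limit} is proved. \qed

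\section{The proof of Theorem \ref{th:cluster}}\label{s:cluster}

In view of Theorem \ref{th:limit}, it suffices to find a global solution of \eqref{eq:limit} which starts close to a constant state and clusters.

\subsection{The planar equation}

We use the reduction of \cite{MFV}. Let
$$
\Lambda=\frac\zeta{2\kappa_0}=4\pi^2\frac\lambda{\lambda_c},
$$
and consider, for $\phi(s,\xi)>0$ with $\xi\in\R/\Z$, the problem
\begin{equation}\label{eq:phi}
\phi\,\pa_s\phi=\pa_\xi^2\phi-\Lambda\phi+\gamma(s)\phi^2,\qquad\gamma=\Lambda\int\phi\,d\xi,\qquad\int\phi^2d\xi=1.
\end{equation}
The last condition is preserved by the evolution. The next proof uses two classical tools for fast diffusion: the sign argument of B\'enilan and Crandall \cite{BC}, and the monotone quotient of Berryman and Holland \cite{BH}.

\begin{prop}\label{p:phi}
Let $\lambda>\lambda_c$ and $\phi_0=(1+\eta\cos2\pi\xi)/\sqrt{1+\eta^2/2}$. If $\eta>0$ is small enough, then \eqref{eq:phi} has a global smooth solution with $\phi(0)=\phi_0$. It is even, bounded and bounded away from zero, and
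$$
\liminf_{s\to\infty}\Bigl(\frac{\max\phi(s)}{\min\phi(s)}\Bigr)^2>K(\lambda).
$$
\end{prop}

\begin{proof}
A local smooth solution exists by parabolic theory. It is even. It is also nonincreasing on $[0,1/2]$, by the maximum principle for $\pa_\xi\phi$.

\subsubsection*{Step 1. Uniform bounds}
Let $G=(\Lambda\phi-\pa_\xi^2\phi)/\phi^2$, so that $\pa_s\phi=\phi(\gamma-G)$. Differentiating the identity $\phi^2G=\Lambda\phi-\pa_\xi^2\phi$ in time, we find
$$
\phi^2\pa_sG=\phi\,\pa_\xi^2G+2\,\pa_\xi\phi\,\pa_\xi G-\phi^2(\gamma-G)G.
$$
For small $\eta$, we have $G>0$ initially, and hence for all time.

The Green function of $\Lambda-\pa_\xi^2$ on $\R/\Z$ is positive, and the ratio of its maximum to its minimum is $\cosh(\sqrt\Lambda/2)$. Therefore $\max\phi\leq\cosh(\sqrt\Lambda/2)\min\phi$. As $\int\phi^2=1$, the function $\phi$ is bounded above and below by positive constants depending only on $\Lambda$. So \eqref{eq:phi} is uniformly parabolic. By the H\"older and Schauder estimates \cite{LSU}, the solution is global and all its derivatives are bounded.

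\subsubsection*{Step 2. The limit points}
Let
$$
e=\int\bigl(|\pa_\xi\phi|^2+\Lambda\phi^2\bigr)d\xi=\int\phi^3G\,d\xi,\qquad V=\int\phi^3d\xi,\qquad\mathcal R=\frac e{V^{2/3}}.
$$
We have $e'=2\int\phi^3G(\gamma-G)$ and $V'=3\int\phi^3(\gamma-G)$. Hence
$$
(\log\mathcal R)'=-\frac2e\int\phi^3\Bigl(G-\frac eV\Bigr)^2d\xi.
$$
By Step 1, the right-hand side is integrable in time and Lipschitz, so it tends to zero. Every limit point $\phi_\infty$ of $\phi(s)$ thus solves $\Lambda\phi_\infty-\phi_\infty''=\gamma_\infty\phi_\infty^2$ for some constant $\gamma_\infty>0$. Since $\Lambda>4\pi^2$, we have for small $\eta$
$$
\mathcal R(0)=\Lambda-\tfrac12(\Lambda-4\pi^2)\eta^2+O(\eta^4)<\Lambda.
$$
Positive constants have $\mathcal R=\Lambda$, so $\phi_\infty$ is not constant.

\subsubsection*{Step 3. The contrast}
The function $y(r)=\gamma_\infty\Lambda^{-1}\phi_\infty(r/\sqrt\Lambda)$ solves $y''=y-y^2$. On $[0,L]$, with $L=\sqrt\Lambda/2$, it decreases from its maximum $b$ to its minimum $a$, and $0<a<1<b$.

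First, $\psi=-y'$ is positive on $(0,L)$, vanishes at both ends, and solves $\psi''+(2y-1)\psi=0$. Testing against $\sin(\pi r/L)$ gives $2a-1<\pi^2/L^2=\lambda_c/\lambda$. Hence
$$
\frac ba>\frac{2\lambda}{\lambda+\lambda_c}.
$$
Second, the first integral of the equation reads $y'^2=\frac23(y-a)(b-y)(y+c_*)$, where $\frac23abc_*=a^2-\frac23a^3>0$. Substitute $y=a\cos^2\vartheta+b\sin^2\vartheta$. Since $b>1$,
$$
L\leq\sqrt6\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{a\cos^2\vartheta+b\sin^2\vartheta}}
\leq\sqrt6\int_0^{\pi/2}\frac{d\vartheta}{\max(\sqrt{a/b},\,2\vartheta/\pi)}
=\frac{\sqrt6\,\pi}2\Bigl(1+\frac12\log\frac ba\Bigr).
$$
As $8>\sqrt6\,\pi$, this gives $2\log(b/a)>L-4=\pi\sqrt{\lambda/\lambda_c}-4$.

So $(b/a)^2>K(\lambda)$ for every limit point. The proposition follows by compactness.
\end{proof}

\subsection{Clusters for the Boltzmann equation}

Let $\phi$ be given by Proposition \ref{p:phi}. Define $P$, $t$ and $x_1$ by
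$$
\frac{d\log P}{ds}=-\frac{10}3\gamma,\quad P(0)=1,\qquad t=\frac5{2\kappa_0}\int_0^sP^{-1/2}ds',\qquad x_1=\int_0^\xi\phi^2d\xi'.
$$
Then $t$ ranges over $[0,\infty)$, and $\xi\mapsto x_1$ is a diffeomorphism of $\R/\Z$. We set
$$
\rho=\phi^{-2},\qquad T=P\phi^2,\qquad u=(\pa_tx_1,0,0),
$$
where $\pa_t$ is taken at fixed $\xi$, and view them as functions of $(t,x_1)$.

Mass is conserved, since $\rho\,dx_1=d\xi$. Moreover $\pa_{x_1}=\phi^{-2}\pa_\xi$, so that
$$
\dv u=\frac{2\pa_t\phi}\phi,\qquad\dv(\kappa\nabla T)=2\kappa_0P^{3/2}\frac{\pa_\xi^2\phi}{\phi^2},\qquad
\rho^2T^{3/2}=\frac{P^{3/2}}\phi,\qquad\frac32P'=-\zeta P^{3/2}\int\phi\,d\xi.
$$
Hence the last equation of \eqref{eq:limit} is exactly \eqref{eq:phi}.

In the momentum equation, the matrices $\rho u\otimes u$, $Su$ and $\Sigma$ are diagonal, and $\rho u$ is odd in $x_1$. The terms other than $\nabla\Pi$ therefore add up to $(j(t,x_1),0,0)$ with $\bar j=0$, which is a gradient. We have obtained a global smooth solution of \eqref{eq:limit}. It obeys Haff's law, since $(P^{-1/2})'=\frac\zeta3\int\phi\,d\xi$ lies between two positive constants.

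Given $\delta$, choose $\eta$ so small that $|M(0)-M_*|\leq\frac\delta2e^{-|v|^2/4}$. By Proposition \ref{p:phi}, there is $t_\delta$ such that
$$
\max_x\rho(t,x)>K(\lambda)\min_x\rho(t,x)\qquad\hbox{for all }\ t\geq t_\delta.
$$
Fix $t_*>t_\delta$ and apply Theorem \ref{th:limit} on $[0,t_*]$, with the truncated datum. For small $\eps$, this datum satisfies $|F^{\rm in}-M_*|\leq\delta e^{-|v|^2/4}$. By \eqref{eq:conv}, the density $n$ converges to $\rho$ uniformly on $[0,t_*]\times\T^3$. The strict inequality above therefore passes to $n$ on $[t_\delta,t_*]$, and Theorem \ref{th:cluster} is proved. \qed

\appendix
\section{Appendix}

We prove Propositions \ref{p:gauss} and \ref{p:poly}. Both rely on a Carleman representation. Let $y$ be one of the outgoing velocities $v'$, $v'_*$, and let $y^\sharp=v+v_*-y$ be the other. Then
\begin{equation}\label{eq:carleman}
\begin{split}
\iiint|z|f(v)g(v_*)\psi(y)\,d\omega\,dv\,dv_*&=\frac1{\pi\beta^2}\iint\frac{\psi(y)f(v)}{|y-v|}\Bigl(\int_{\Gamma_{y,v}}g\,dS\Bigr)dv\,dy\\
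&=\frac1{\pi\beta^2}\iint\frac{\psi(y)g(v_*)}{|y-v_*|}\Bigl(\int_{\Gamma'_{y,v_*}}f\,dS\Bigr)dv_*\,dy.
\end{split}
\end{equation}
Here $\Gamma_{y,v}$ (resp.\ $\Gamma'_{y,v_*}$) is the set of the $v_*$ (resp.\ $v$) for which $y$ is a possible outcome. Each of these sets is a plane or a sphere.

To check this for $y=v'$, note that $v'$ is uniformly distributed on the sphere $\{\Phi=0\}$, where
$$
\Phi=|y-v|^2+\beta(y-v)\cdot(v-v_*).
$$
Thus $|z|\,d\omega=(\pi\beta)^{-1}\delta(\Phi)\,dy$. On $\{\Phi=0\}$, we have $|\nabla_{v_*}\Phi|=\beta|y-v|$ and $|\nabla_v\Phi|=\beta|y-v_*|$, and \eqref{eq:carleman} follows. The case $y=v'_*$ is obtained by exchanging $v$ and $v_*$.

The area of a plane or a sphere inside a ball of radius $r$ is at most $4\pi r^2$. So, for any such surface $\Gamma$ and any $r>0$,
\begin{equation}\label{eq:area}
\int_{\Gamma\cap\{\la v\ra\geq r\}}\la v\ra^{-4}dS\leq C\min(1,r^{-2}).
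\end{equation}

\subsubsection*{Proof of Proposition \ref{p:gauss}}
Write $2Q_\alpha(F,f)=-\nu_Ff+K_\alpha f$, and let $\mathsf k_\alpha(y,v)$ be the kernel of $M^{-1/2}K_\alpha M^{1/2}$. Collisions dissipate energy, so $M(v)M(v_*)\leq M(y)M(y^\sharp)$. Since $|F|\leq CM^{3/4}$ and $y^\sharp-v_*=v-y$, we have on $\Gamma_{y,v}$
$$
|F(v_*)|\sqrt{M(v)/M(y)}\leq CM(v_*)^{1/4}M(y^\sharp)^{1/2}\leq Ce^{-c|v_*|^2}e^{-c|y-v|^2}.
$$
By \eqref{eq:carleman} and \eqref{eq:area}, it follows that
$$
|\mathsf k_\alpha(y,v)|\leq C|y-v|^{-1}e^{-c|y-v|^2}.
$$
The contribution of $\nu_fF$ obeys the same bound. As $|\nu_F|\leq C\la v\ra$, the first assertion follows.

Now take $F=M$ and let $\alpha\to1$. For $y\neq v$, the surfaces $\Gamma_{y,v}$ converge locally smoothly, so that $\mathsf k_\alpha\to\mathsf k_1$ pointwise. The majorant above is in $L^1\cap L^2$. Hence, for each $R$, the operator $1_{|y|\leq R}(K_\alpha-K_1)$ tends to zero in Hilbert-Schmidt norm. The convergence is uniform in $(t,x)$, since $(\rho,T)$ stays in a compact set. The region $|y|>R$ contributes at most $CR^{-1/2}\|f\|\|g\|_\nu$. This gives the second assertion. \qed

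\subsubsection*{Proof of Proposition \ref{p:poly}}
We may assume that $f,g,\psi\geq0$. Set $\Psi=\la\cdot\ra^k\psi$. Since $\la y\ra\leq\la v\ra\la v_*\ra$, the second form of \eqref{eq:carleman} and \eqref{eq:area} give
$$
\iiint|z|\,g(v_*)\Psi(y)^2\frac{\la y\ra^4}{\la v\ra^4}\,d\omega\,dv\,dv_*
\leq C\iint\Psi(y)^2\frac{\la y\ra^2\la v_*\ra^2g(v_*)}{|y-v_*|}\,dv_*\,dy
\leq C\|\la v\ra^5g\|_{L^2}\|\psi\|_{X_+}^2,
$$
with $C$ independent of $k$. For a set $\Omega$ of pairs $(v,v_*)$, define
$$
\Theta(v)=\iint1_\Omega\,|z|\,g(v_*)\Bigl(\frac{\la y\ra}{\la v\ra}\Bigr)^{2k-4}d\omega\,dv_*.
$$
The Cauchy-Schwarz inequality yields
\begin{equation}\label{eq:schur}
\iiint1_\Omega|z|f(v)g(v_*)\psi(y)\la y\ra^{2k}d\omega\,dv\,dv_*
\leq C\|\la v\ra^5g\|_{L^2}^{1/2}\,\|\Theta^{1/2}f\|_X\,\|\psi\|_{X_+}.
\end{equation}

For $\Omega=\{|v_*|\leq|v|\}$, we have $\la y\ra\leq\sqrt2\la v\ra$, and so $\Theta\leq C\la v\ra\|g\|_{L^1}$. The complementary region is handled by exchanging $f$ and $g$. Together with $|\nu_g|\leq C\la v\ra\|g\|_X$, this proves \eqref{eq:bil}.

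For \eqref{eq:garding}, take $\Omega=\R^6$, $f=\psi=|h|$, and for $g$ a fixed Gaussian above $M$. As $|v|\to\infty$ with $v_*$ fixed, $\la y\ra^2/\la v\ra^2$ is asymptotic to
$$
1-\beta\Bigl(1-\frac\beta2\Bigr)\Bigl(1-\omega\cdot\frac v{|v|}\Bigr)\quad\hbox{if }y=v',\qquad
\frac{\beta^2}2\Bigl(1-\omega\cdot\frac v{|v|}\Bigr)\quad\hbox{if }y=v'_*.
$$
In both cases, the average over $\omega$ of the power $k-2$ is at most $C/k$, uniformly in $\beta\in[3/4,1]$. By dominated convergence, $\Theta\leq Ck^{-1}\la v\ra+C_k$, with $C$ independent of $k$. So \eqref{eq:schur} bounds the gain terms in \eqref{eq:garding} by
$$
C\bigl(k^{-1/2}\|h\|_{X_+}+C_k\|h\|_X\bigr)\|h\|_{X_+}.
$$
Since $\nu_M\geq c\la v\ra$, Inequality \eqref{eq:garding} holds for large $k$. \qed

\end{document}
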